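\documentclass{amsart}
\usepackage{amssymb}
\newcommand{\pa}{\partial}
\newcommand{\ep}{\epsilon}
\newcommand{\RR}{\mathbb R}
\newcommand{\cG}{\mathcal G}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\Area}{\operatorname{Area}}
\newcommand{\II}{\mathrm{II}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title[Spacetimes from extremal areas]{Determining a spacetime from the areas of extremal surfaces of codimension two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the areas of spacelike extremal surfaces of codimension two determine a smooth Lorentzian metric, up to isometry, across a strictly convex spacelike hypersurface, in every dimension $n\ge3$. Under a foliation condition we obtain a global result: if a spacetime with timelike boundary is known in the past and near the boundary, the areas of boundary-anchored extremal surfaces determine the rest of the foliated region. No analyticity, genericity, symmetry or field equation is assumed, and the two metrics being compared need not be close. The condition holds for cut-off anti-de Sitter space and its small smooth perturbations.
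\end{abstract}

\maketitle

\section{Introduction}
Let $(M,g)$ be a smooth, time-oriented Lorentzian manifold with boundary, of dimension $n\ge3$, and put $k=n-2$. An \emph{extremal surface} is a compact, connected, embedded, spacelike $k$-dimensional submanifold $\Sigma$ with zero mean curvature vector, which meets $\pa M$ transversally and exactly along $\pa\Sigma\ne\emptyset$. We call $\pa\Sigma$ its \emph{anchor}. We ask whether the area, as a function of the anchor, determines $g$. The linearization of this problem is, up to a factor $1/2$, the transform
\begin{equation}\label{eq:R}
Rf(\Sigma)=\int_\Sigma\tr_\Sigma f\,dA
\end{equation}
of symmetric $2$-tensors. Diffeomorphisms fixing $\pa M$ do not change the data. Correspondingly, $R$ annihilates the \emph{potential} tensors $d^sv$, where $d^s$ is the symmetrized covariant derivative and the one-form $v$ vanishes on $\pa M$.

This is the geometric form of the bulk reconstruction problem of the AdS/CFT correspondence. According to Ryu and Takayanagi \cite{RT} in the static case, and to Hubeny, Rangamani and Takayanagi \cite{HRT} in general, these areas are entanglement entropies of the boundary theory. The question is thus whether entanglement determines the spacetime.

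Most of the rigorous work concerns Riemannian metrics. Alexakis, Balehowsky and Nachman \cite{ABN} recover metrics on $3$-balls from least areas under geometric restrictions, and C\^arstea, Lassas, Liimatainen and Tzou \cite{CLLT} treat $3$-manifolds foliated by minimal surfaces. For hypersurfaces of any dimension, Busch, Liimatainen, Salo and Tzou \cite{BLST} recover small conformal perturbations of an analytic metric. Grebnev, Stefanov, Uhlmann and Zhou \cite{GSUZ} show that on Euclidean hyperplanes the kernel of \eqref{eq:R} also contains transverse traceless tensors. For general codimension see also \cite{Chien}.

In Lorentzian signature the closest work is that of Bao, Cao, Fischetti and Keeler \cite{BCFK}, continued in \cite{BCFPZ}. They argue, at a physical level of rigor, that the areas of \emph{two-dimensional} extremal surfaces fix the metric in a region that these surfaces foliate. Such surfaces have codimension two only when $n=4$. The restriction comes from a reduction to the Calder\'on problem for the Jacobi operator. Uniqueness in the Calder\'on problem in higher dimensions has recently been announced for metrics and for unitary connections \cite{O1,O2}. Those statements do not cover our Jacobi operator, which has a matrix potential and acts on a bundle with an indefinite metric. We know of no uniqueness theorem in the literature for general smooth spacetimes of dimension $n\ge5$.

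Our approach comes from the local inversion of the geodesic X-ray transform on tensors by Stefanov, Uhlmann and Vasy \cite{SUV}, which builds on \cite{UV}. Their idea is to average the data over geodesics almost tangent to a convex foliation, conjugate by an exponential weight, and impose a solenoidal gauge twisted by the same weight. The resulting system is elliptic at finite frequencies as well as at infinite ones. We show that this works for extremal surfaces, provided the leaves are \emph{spacelike}. Thus the layers are stripped in time, not in depth.

To state the results, call $\Sigma$ \emph{nondegenerate} if its Jacobi operator has no Dirichlet kernel. By the implicit function theorem, every anchor close to $\pa\Sigma$ then bounds exactly one extremal surface close to $\Sigma$. Closeness and continuity of submanifolds refer to the $C^\infty$ topology. Let $t$ be a smooth function on $M$, let $p$ be an interior point where $dt$ is timelike, and let $P$ be a hyperplane in $\ker dt(p)$. A \emph{probe} at $(p,P)$ is a nondegenerate extremal surface $\Sigma\ni p$ with $T_p\Sigma=P$, such that $t|_\Sigma$ attains its maximum only at $p$ and has negative definite Hessian there.

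\begin{thm}\label{thm:local}
Let $t(p)=0$, and let $g'$ be a smooth Lorentzian metric equal to $g$ on $\{t\le0\}$. Suppose that for every hyperplane $P\subset\ker dt(p)$ there is a probe $\Sigma_P$ at $(p,P)$ with the following property: for all anchors $\Gamma$ close to $\pa\Sigma_P$, the $g$-extremal and the $g'$-extremal surface near $\Sigma_P$ with anchor $\Gamma$ have the same area.

Then there is a diffeomorphism $\Psi$ between neighborhoods of $p$, equal to the identity on $\{t\le0\}$, such that $\Psi^*g'=g$.
\end{thm}

The hypothesis makes sense because $g$ and $g'$ agree to infinite order on $\Sigma_P$, which is therefore a nondegenerate extremal surface for both. The local existence of probes is a convexity condition. Let $h$ be the induced metric of the level set, $\nu$ its unit normal with $dt(\nu)>0$, and $\II(e,e)=g(\nabla_e\nu,e)$. If
\begin{equation}\label{eq:convex}
(\tr\II)\,h-\II>0\quad\text{at }p,
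\end{equation}
in particular if $\II>0$, then any sufficiently small coordinate ball about $p$, taken as $M$, contains probes for all $P$; see Proposition~\ref{prop:examples}.

For the global result let $M=I\times M_0$, where $I$ is an open interval with coordinate $t$ and $M_0$ is a compact connected manifold with boundary. Assume that $dt$ and $\pa_t$ are timelike. Fix a compact set $B$ in the interior of $M_0$ and an interval $(t_0,t_1)\subset I$ with $t_0<0<t_1\le\infty$. The unknown region is
\[
\Omega=\{t\ge0\}\cap(I\times B).
\]
Let $\cG$ be an open set of anchors, and let $\Sigma(\Gamma)$, $\Gamma\in\cG$, be a continuous family of nondegenerate $g$-extremal surfaces with $\pa\Sigma(\Gamma)=\Gamma$. The foliation condition is the following.
\begin{itemize}
\item[(F)] There are anchors $\Gamma_{z,P}\in\cG$, depending continuously on $z\in(t_0,t_1)\times B$ and on the hyperplane $P\subset\ker dt(z)$, such that $\Sigma_{z,P}=\Sigma(\Gamma_{z,P})$ is a probe at $(z,P)$.
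\end{itemize}

\begin{thm}\label{thm:global}
Assume \textup{(F)}. Let $g'$ be a smooth time-oriented Lorentzian metric on $M$, equal to $g$ outside $\Omega$. Let $\Sigma'(\Gamma)$, $\Gamma\in\cG$, be a continuous family of $g'$-extremal surfaces with $\pa\Sigma'(\Gamma)=\Gamma$, such that $\Sigma'(\Gamma_{z,P})=\Sigma_{z,P}$ when $t(z)<0$. If
\[
\Area_{g'}\Sigma'(\Gamma)=\Area_g\Sigma(\Gamma),\qquad\Gamma\in\cG,
\]
then there is an isometric embedding $\Psi:(\{t<t_1\},g)\to(M,g')$ equal to the identity outside $\Omega$. If moreover $t_1=\infty$ and $g=g'$ for large $t$, then $\Psi$ is a diffeomorphism of $M$.
\end{thm}

No convexity, nondegeneracy or closeness to $g$ is required of $g'$. Condition (F) holds, for all time, on cylinders in anti-de Sitter and Minkowski space and for all their small smooth perturbations (Proposition~\ref{prop:examples}). A typical situation is a spacetime that starts as the vacuum and is later excited by arbitrary matter.

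\begin{rem}
Theorem~\ref{thm:global} does not solve the reconstruction problem without hypotheses. The boundary is at finite distance and the metric is known near it, as in \cite{BLST}. The surfaces vary continuously, as in \cite{BCFK}. The past is known, which \cite{BCFK} does not require; we do not know how to remove this assumption.
\end{rem}

Two ingredients are needed beyond \cite{SUV}. First, for $n\ge4$ the averages of $Rf$ are not elliptic modulo potentials, because of tensors like those in \cite{GSUZ}. We restore ellipticity by also differentiating $Rf$ in the curvature of the surface. Second, the nonlinear theory for geodesics \cite{SUV21} rests on a pseudolinearization identity, which we do not have. We use only that the remainder in the linearization is quadratic. Combining this with interpolation is familiar from perturbative results such as \cite{CDS}. Here we iterate it in the large parameter of the weight, in the spirit of a Nash--Moser scheme.

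Section~\ref{sec:idea} sets up the problem and states the linear estimate. Section~\ref{sec:elliptic} proves ellipticity. In Section~\ref{sec:gauge} we treat the gauge, carry out the iteration and prove the theorems.

\section{The strategy and the semiclassical algebra}\label{sec:idea}
Throughout this section and the next we are in the setting of Theorem~\ref{thm:local}. In suitable coordinates the difference $f$ of the metrics is supported in $\{x\ge\kappa|y|^2\}$, and $Rf$ is quadratically small in $f$. We shall estimate $e^{-\tau x}f$ by $e^{-\tau x}Rf$, losing finitely many derivatives and powers of $\tau$. The level sets of $x$ are spacelike. This is what makes every covector conormal to a \emph{spacelike} $k$-plane tangent to a level set.

We first need enough extremal surfaces. The next lemma is the Lax--Malgrange duality argument; for minimal surfaces it is used in \cite{BLST}.

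\begin{lemma}\label{lem:jets}
Let $\Sigma$ be a nondegenerate extremal surface, $L$ its Jacobi operator and $p$ an interior point of $\Sigma$. If a normal field $u$ satisfies $Lu(p)=0$, then its $2$-jet at $p$ is that of a solution of $Lu=0$ on $\Sigma$.
\end{lemma}

\begin{proof}
The principal part of $L$ is the scalar Laplacian of $\Sigma$, and $L$ is formally self-adjoint for the indefinite metric of the normal bundle. Its Dirichlet problem has index zero, so it is uniquely solvable. Let $\ell$ be a functional on $2$-jets at $p$ that vanishes on all solutions, and solve $LG=\ell$, $G|_{\pa\Sigma}=0$. By Green's formula $G$ has zero Cauchy data on $\pa\Sigma$. Every component of $\Sigma\setminus\{p\}$ meets $\pa\Sigma$, so $G$ is supported at $p$ by unique continuation \cite{Ar}. Since $LG$ has order at most two, $G$ has order zero. Hence $\ell$ vanishes on every jet with $Lu(p)=0$.
\end{proof}

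Write the surfaces near $\Sigma$ as graphs in a tubular neighborhood whose fibers over $\pa\Sigma$ lie in $\pa M$. Choose finitely many Jacobi fields realizing all the jets in the lemma. Using combinations of their boundary values as Dirichlet data, we get a smooth finite-dimensional family $\Sigma_\theta$ of extremal surfaces with $\Sigma_0=\Sigma$.

In coordinates near $p$, a graph $\Phi$ with induced metric $\gamma$ is extremal when $\gamma^{ij}\pa_i\pa_j\Phi$ equals a certain smooth function of the $1$-jet of $\Phi$. The $2$-jets that solve this equation form an affine bundle over the $1$-jets, modelled on the $\gamma$-trace-free Hessians. By the lemma, taking the $2$-jet of $\Sigma_\theta$ at a point near $p$ is a submersion into this bundle. Thus \emph{every solution $2$-jet close to that of $\Sigma$ at $p$ is attained by some $\Sigma_\theta$, with $\theta$ depending smoothly on the jet.}

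In particular, small perturbations of $\Sigma_P$ serve as probes, with the equal area property, for all planes near $P$. By compactness we may assume that the Hessians of $t|_{\Sigma_P}$ at $p$ are negative definite uniformly in $P$.

Next we choose coordinates. In any chart, let $H=\{t+\kappa_0|z-p|^2=0\}$. Take $\kappa_0>0$ so small that the defining function of $H$ still has negative definite Hessian at $p$ on every $\Sigma_P$. Near $p$ the hypersurface $H$ is spacelike and lies in $\{t\le0\}$. Let $E$ and $E'$ be its normal exponential maps for $g$ and $g'$. Since $t$ is monotone along the normal geodesics, $\Psi=E'\circ E^{-1}$ is the identity on $\{t\le0\}$ near $p$. We extend it by the identity to $\{t\le0\}$ and replace $g'$ by $\Psi^*g'$, which preserves the hypotheses. In the coordinates $z=(x,y)$ given by $E$, with $p=0$ and $x$ increasing with $t$,
\[
g=-dx^2+h(x,y,dy),\qquad g'=g+f.
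\]
We take $h$ to be Euclidean at $0$. The tensor $f$ is \emph{tangential}, meaning that it has no $dx$ components. As $x$ is a positive multiple of the defining function of $H$, near $0$ we have
\begin{equation}\label{eq:support}
\supp f\subset\{t\ge0\}\subset\{x\ge\kappa|y|^2\}
\end{equation}
for some $\kappa>0$, and $x|_{\Sigma_P}$ has negative definite Hessian at $0$. Theorem~\ref{thm:local} amounts to the statement that $f=0$ near $0$.

\begin{lemma}\label{lem:quadratic}
For the family $\Sigma_\theta$ through $\Sigma_P$ and small $\theta$,
\[
|Rf(\Sigma_\theta)|\le C\max_{j\le2}\sup_{\Sigma_\theta}|\pa^jf|^2.
\]
\end{lemma}

\begin{proof}
Let $e_\theta=\max_{j\le2}\sup_{\Sigma_\theta}|\pa^jf|$. Let $\Sigma_\theta$, and the $g'$-extremal surface $\Sigma'_\theta$ with the same anchor, be the graphs of $\varphi$ and $\varphi'$ over $\Sigma_P$. Denote by $\mathcal E$ the Euler--Lagrange operator of the $g'$-area. Then $\mathcal E(\varphi')=0$. Since $\Sigma_\theta$ is $g$-extremal, $\|\mathcal E(\varphi)\|_{C^{0,1/2}}\le Ce_\theta$.

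We have $\mathcal E(\varphi)=L_\theta(\varphi-\varphi')$, where $L_\theta$ is the average of $D\mathcal E$ on the segment from $\varphi'$ to $\varphi$. As $\theta\to0$, $L_\theta$ tends to the Jacobi operator of $\Sigma_P$, and $\varphi-\varphi'$ vanishes on the boundary. So $\|\varphi-\varphi'\|_{C^{2,1/2}}\le Ce_\theta$. Because $\varphi'$ is a critical point,
\[
\Area_{g'}\Sigma_\theta=\Area_{g'}\Sigma'_\theta+O(e_\theta^2)=\Area_g\Sigma_\theta+O(e_\theta^2).
\]
The left side also equals $\Area_g\Sigma_\theta+\frac12Rf(\Sigma_\theta)+O(e_\theta^2)$.
\end{proof}

We now parameterize the surfaces. Given $P$, rotate $y=(y',y'')\in\RR^k\times\RR$ so that $P$ is spanned by the $\pa_{y'}$. Fix also a real symmetric trace-free $k\times k$ matrix $Q_0$. For small $(z,\lambda,b,\sigma)\in\RR^n\times\RR^k\times\RR^k\times\RR$ we can choose, smoothly, a member $\Sigma(z,\lambda,b,\sigma)$ of the family, equal to $\Sigma_P$ when all parameters vanish, which near $z$ is a graph
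\[
q\mapsto z+(\mathsf x(q),q,\mathsf y(q)),\qquad \mathsf x(q)=\lambda\cdot q+O(|q|^2),\quad\mathsf y(q)=b\cdot q+O(|q|^2),
\]
with
\begin{equation}\label{eq:bend}
\pa_\sigma\mathsf x=O(|q|^3),\qquad\pa_\sigma\mathsf y=\tfrac12Q(q,q)+O(|q|^3).
\end{equation}
Here $Q=Q(z,\lambda,b)$ is the $\gamma$-trace-free part of $Q_0$, so $Q(0,0,0)=Q_0$.

Fix a small $r>0$, and then restrict the parameters to a small neighborhood of $0$ on which the following hold:
\begin{itemize}
\item Lemma~\ref{lem:quadratic} applies;
\item the graph is defined for $|q|\le r$, and $\mathsf x$ is uniformly strictly concave there;
\item the rest of the surface, outside the graph over $|q|<r/2$, lies in $\{t<0\}$.
\end{itemize}
Let $\psi\in C_c^\infty(\{|q|<r\})$ equal $1$ for $|q|\le r/2$. For any tensor $F$ put
\[
R_\psi F(z,\lambda,b,\sigma)=\int\psi(q)\,\tr_\Sigma F\,dA,
\]
the integral being over the graph. Then $R_\psi f=Rf$, and by concavity
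\begin{equation}\label{eq:height}
x\le x(z)+C|\lambda|^2\quad\text{on the graph.}
\end{equation}

The weight will be $e^{-x/\ep^2}$, with $\ep>0$ small, and we use surfaces with slope $\lambda=O(\ep)$. This is the scaling in Vasy's semiclassical version \cite{Va} of the scattering calculus of \cite{UV,SUV}. Tensors and one-forms are written as
\[
F=e^{x/\ep^2}\Big(u_{00}\frac{dx^2}{\ep^2}+2u_{0j}\frac{dx\,dy^j}{\ep}+u_{ij}\,dy^idy^j\Big),\qquad
V=e^{x/\ep^2}\Big(v_0\frac{dx}{\ep}+v_j\,dy^j\Big).
\]
Let $\phi$ be a cutoff with small support, equal to $1$ near $z=0$. Let $\chi(\lambda,b)$ be any smooth compactly supported function, with $b$ restricted to the small range above. We define
\begin{equation}\label{eq:N}
\begin{aligned}
Nu(z)&=\ep^{-k}e^{-x/\ep^2}\phi(z)\int\chi(\lambda,b)\,R_\psi F(z,\ep\lambda,b,0)\,d\lambda\,db,\\
N'u(z)&=\ep^{-k-1}e^{-x/\ep^2}\phi(z)\int\chi(\lambda,b)\,(\pa_\sigma R_\psi F)(z,\ep\lambda,b,0)\,d\lambda\,db.
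\end{aligned}
\end{equation}
These operators depend on $P$, $Q_0$ and $\chi$. They are the \emph{averaging operators}.

Let $S^m$ denote the classical symbols $a(z,\zeta,\ep)$ of order $m$ in $\zeta=(\xi,\eta)$ that are smooth in $(z,\ep)$ down to $\ep=0$. We only need them for $z$ in a compact set. The class $\Psi^m$ consists of their left quantizations $a(z,\ep^2D_x,\ep D_y,\ep)$, and $H^s_\ep$ is the Sobolev space defined by $\ep^2D_x$ and $\ep D_y$. In the variables $(x/\ep,y)$ this is the usual semiclassical calculus on $\RR^n$ with parameter $\ep$, with uniform symbol bounds. So the usual results on composition, boundedness, pseudolocality and elliptic parametrices apply \cite{Zw}. An operator is \emph{negligible} if it is $O(\ep^\infty)$ from $H^{-s}_\ep$ to $H^s_\ep$ for every $s$.

By the \emph{symbol} of an operator we mean $a|_{\ep=0}$. After division by $\langle\zeta\rangle^m$ it extends continuously to the radial compactification of $\RR^n_\zeta$, and at fiber infinity it is given by the leading homogeneous part. Ellipticity means injectivity on the whole compactified fiber.

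\begin{thm}\label{thm:estimate}
There are finitely many averaging operators $N_j$, a neighborhood $U_0$ of $0$ and constants $C,\ep_0>0$ such that
\[
\|u\|_{L^2}\le C\sum_j\|N_ju\|_{H_\ep^{k+3}}
\]
for all $\ep<\ep_0$ and all tangential $u\in C_c^\infty(U_0)$.
\end{thm}

\section{Ellipticity modulo potential tensors}\label{sec:elliptic}
We show that the averaging operators are pseudodifferential, and that together with a gauge term they form an elliptic system. Put
\[
W(\lambda,b)u=\sqrt{\det\gamma}\,\gamma^{ij}u(E_i,E_j),\qquad\gamma=\mathrm{Id}+b\otimes b,\quad E_i=(\lambda_i,e_i,b_i),
\]
where $e_1,\dots,e_k$ is the standard basis of $\RR^k$.

\begin{prop}\label{prop:psdo}
We have $N\in\Psi^{-k}$ and $N'\in\Psi^{-k-1}$. At $z=0$ the leading homogeneous parts of their symbols are, respectively,
\begin{gather}
(2\pi)^k\int\chi\,W(\lambda,b)\,\delta(\xi\lambda+\eta'+\eta''b)\,d\lambda\,db,\label{eq:symN}\\
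\iint\chi\Big(QT\cdot\pa_bW+\frac i2\eta''Q(T,T)W\Big)e^{i(\xi\lambda+\eta'+\eta''b)\cdot T}\,dT\,d\lambda\,db,\label{eq:symN'}
\end{gather}
where $Q=Q(0,0,b)$ and the second integral is oscillatory.
\end{prop}

\begin{proof}
Set $q=\ep T$. The points of $\Sigma(z,\ep\lambda,b,0)$ are $z+(\ep^2X,\ep T,\ep Y)$, where
\[
X=\lambda\cdot T+\alpha(T,T),\qquad Y=b\cdot T+\ep\beta(T,T).
\]
The quadratic forms $\alpha,\beta$ depend smoothly on $(z,\ep\lambda,b,\ep T)$, and $\alpha$ is uniformly negative definite. Let $O(T^j)$ denote a finite sum of monomials in $T$ of degree at least $j$, with coefficients smooth in $(z,\lambda,b,\ep T,\ep)$. Consider
\[
K_ju(z)=\iint a\,e^Xu\big(z+(\ep^2X,\ep T,\ep Y)\big)\,dT\,d\lambda\,db,
\]
where $a=O(T^j)$ has compact support in $(z,\lambda,b)$ and is supported in $|\ep T|<r$. The full symbol of $K_j$ is
\begin{equation}\label{eq:full}
\iint a\,e^{(1+i\xi)X+i\eta'\cdot T+i\eta''Y}\,dT\,d\lambda\,db.
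\end{equation}
We claim that it lies in $S^{-k-j}$.

Write $T=\rho\omega$ with $|\omega|=1$. The Jacobian of $(X/\rho,Y/\rho)$ with respect to the components of $\lambda$ and $b$ along $\omega$ is
\[
\begin{pmatrix}1+O(\ep\rho)&O(\rho)\\O(\ep^2\rho)&1+O(\ep\rho)\end{pmatrix}.
\]
Since $\ep\rho\le r$, its determinant is $1+O(r)$. As $r$ is small, it is invertible, and the inverse and all its derivatives grow at most polynomially in $\rho$. Thus $(\lambda,b)\mapsto(X/\rho,Y/\rho)$ is a submersion. Pushing forward by it, we write \eqref{eq:full} as the Fourier transform in $Z=(X,T,Y)$ of
\[
\rho^{j-2}\,\mathcal K(z,\ep,\rho,\omega,X/\rho,Y/\rho).
\]
Here $\mathcal K$ is smooth down to $\rho=0$ and $\ep=0$, and is supported where $|X/\rho|+|Y/\rho|\le C\langle\rho\rangle$. Because $e^X\le Ce^{-c\rho^2}$, all derivatives of $\mathcal K$ are $O(e^{-c\rho^2/2})$.

This kernel is smooth and rapidly decreasing away from $Z=0$. At $Z=0$, Taylor's formula in $\rho$ expands it into homogeneous functions, smooth off the origin, of degrees $j-2,j-1,\dots$. As $n=k+2$, its Fourier transform is a classical symbol of order $-k-j$, which proves the claim. At $\ep=0$ the leading term is obtained by replacing $X$ by $\lambda\cdot T$, $Y$ by $b\cdot T$, $e^X$ by $1$, and $a$ by its part of degree $j$. We also note that $K_j$ is negligible if $a$ is supported in $|\ep T|\ge r/2$, since then $\rho\ge r/(2\ep)$ on the support of $\mathcal K$.

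On the surface we have
\begin{equation}\label{eq:integrand}
\ep^{-k}e^{-x(z)/\ep^2}\tr_\Sigma F\,dA=e^X\sqrt{\det\gamma}\,\gamma^{ij}u(E_i,E_j)\,dT,
\end{equation}
where now $E_i=(\pa_{T_i}X,e_i,\pa_{T_i}Y)$. The induced metric $\gamma$ is a smooth function of the point and of the slopes $\ep\pa_TX$, $\pa_TY$. It equals $\mathrm{Id}+b\otimes b$ at $z=0$, $\ep=0$. Hence $N$ has the form $K_0$, and \eqref{eq:symN} follows.

For $N'$, formula \eqref{eq:bend} gives
\[
\ep^{-1}\pa_\sigma X=O(T^3),\qquad\ep^{-1}\pa_\sigma Y=\tfrac12Q(T,T)+\ep\,O(T^3).
\]
Applying $\ep^{-1}\pa_\sigma$ to \eqref{eq:integrand}, we find
\[
N'=K_1+K_2\,\ep\pa_{y''}+K_3\,(1+\ep^2\pa_x).
\]
In $K_1$ the derivative falls on $\gamma$ and the $E_i$. At $z=0$, $\ep=0$, the degree one part of its amplitude is $\chi\,QT\cdot\pa_bW$. The degree two part of the amplitude of $K_2$ is $\frac12\chi\,Q(T,T)W$. The first two terms have order $-k-1$ and the third has order $-k-2$. This gives \eqref{eq:symN'}.
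\end{proof}

Let $d_\ep v$ be the tensor $u$ that corresponds to $F=\ep\,d^sV$. In terms of the Christoffel symbols of $g$,
\begin{equation}\label{eq:d}
\begin{aligned}
(d_\ep v)_{00}&=(\ep^2\pa_x+1)v_0,\\
(d_\ep v)_{0j}&=\tfrac12\big((\ep^2\pa_x+1)v_j+\ep\pa_jv_0\big)-\ep^2\Gamma^l_{xj}v_l,\\
(d_\ep v)_{ij}&=\tfrac12\ep(\pa_iv_j+\pa_jv_i)-\Gamma^x_{ij}v_0-\ep\Gamma^l_{ij}v_l.
\end{aligned}
\end{equation}
Let $\delta_\ep$ be the adjoint of $d_\ep$ for Lebesgue measure and the \emph{Euclidean} inner product of the components. The equation $\delta_\ep u=0$ is our version of the Witten-type gauge of \cite{SUV}.

\begin{lemma}\label{lem:d}
The operator $d_\ep\in\Psi^1$ is elliptic. The operators $Nd_\ep$ and $N'd_\ep$ are negligible.
\end{lemma}

\begin{proof}
At a finite point, the first two rows of \eqref{eq:d} give a triangular system for $v$ with diagonal entries $1+i\xi$ and $(1+i\xi)/2$. At fiber infinity the symbol is the symmetric product with $i\zeta$, which is injective.

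On an extremal surface, $\tr_\Sigma d^sV$ is the divergence of the restriction of $V$. So
\[
R_\psi d^sV=-\int V(\nabla^\Sigma\psi)\,dA.
\]
This identity and its $\sigma$-derivative express $Nd_\ep$ and $N'd_\ep$ through operators $K_j$ with amplitudes supported in $|\ep T|\ge r/2$, composed with powers of $\ep$ and first order differential operators.
\end{proof}

In particular, the symbols of the averaging operators vanish on the range of the symbol of $d_\ep$. The next proposition rests on the converse, which is proved in the two lemmas that follow it.

\begin{prop}\label{prop:elliptic}
There are finitely many averaging operators $N_j$ such that the system $(\delta_\ep,N_1,N_2,\dots)$, each entry taken with its own order, is elliptic over a neighborhood $U$ of $0$.
\end{prop}

\begin{proof}
Let $\zeta$ be a point of the compactified fiber over $0$, and let $u$ be a unit complex tensor killed by the symbol of $\delta_\ep$ at $\zeta$. Then $u$ is orthogonal to the range of the symbol of $d_\ep$. By Lemmas~\ref{lem:infinity} and \ref{lem:finite}, the symbol of some averaging operator does not kill $u$. This is an open condition on $(\zeta,u)$, and these pairs form a compact set, so finitely many operators suffice. Injectivity persists for $z$ near $0$.
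\end{proof}

Both lemmas use the following fact. A symmetric tensor $u$ on $\RR^{n-1}$ whose trace on every hyperplane vanishes is zero. Indeed, $u(\omega,\omega)=\tr u$ for all unit $\omega$, so $\tr u=(n-1)\tr u$, and $n\ge3$.

\begin{lemma}\label{lem:infinity}
At $z=0$ and at fiber infinity, a tensor killed by the symbols of all averaging operators lies in the range of the symbol of $d_\ep$.
\end{lemma}

\begin{proof}
Let $u$ be such a tensor. We may change it by any element of that range.

Suppose first that $\xi\ne0$. Then we can make $u$ tangential. Take any $P$. Since $\chi$ is arbitrary, \eqref{eq:symN} gives $W(\lambda,b)u=0$ whenever $\xi\lambda+\eta'+\eta''b=0$. The choice $b=0$, $\lambda=-\eta'/\xi$ yields $\tr_Pu=0$. Hence $u=0$.

Now let $\xi=0$. Take $P=\eta^\perp$, so that $\eta'=0$, and normalize $\eta''=1$. We can arrange that all components of $u$ with an index $y''$ vanish. By \eqref{eq:symN},
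\[
0=W(\lambda,0)u=u_{00}|\lambda|^2+2\sum_{i\le k}u_{0i}\lambda_i+\tr_Pu
\]
for all $\lambda\in\RR^k$. So $u$ is a trace-free tensor on $P$. If $k=1$, it is zero.

If $k\ge2$ we use $N'$. For such $u$,
\[
W(\lambda,b)u=-G(b),\qquad G(b)=\frac{u(b,b)}{\sqrt{1+|b|^2}}.
\]
For a test function $\varphi$ we have $\iint T^\mu\varphi(b)e^{ib\cdot T}\,dT\,db=(2\pi)^k(i\pa_b)^\mu\varphi(0)$. As $G$ vanishes to second order at $0$, only terms with two derivatives on $G$ survive in \eqref{eq:symN'}. Its value on $u$ is therefore
\[
-(2\pi)^k\big(2i\tr(Q_0u)-i\tr(Q_0u)\big)\int\chi(\lambda,0)\,d\lambda.
\]
Thus $\tr(Q_0u)=0$ for all real symmetric trace-free $Q_0$, and $u=0$.
\end{proof}

\begin{lemma}\label{lem:finite}
The conclusion of Lemma~\ref{lem:infinity} also holds at every finite point $\zeta$.
\end{lemma}

\begin{proof}
Since $1+i\xi\ne0$, by \eqref{eq:d} we may assume that $u$ is tangential. Take any $P$. By \eqref{eq:full} and \eqref{eq:integrand}, the symbol of $N$ applied to $u$ is
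\[
\int\chi(\lambda,b)\,W(0,b)u\,\Big(\int_{\RR^k}e^{(1+i\xi)(\lambda\cdot T+\alpha(T,T))+i(\eta'+\eta''b)\cdot T}\,dT\Big)\,d\lambda\,db.
\]
At $z=0$, $\ep=0$ the form $\alpha$ depends only on $b$, and it is negative definite. So the inner integral is a convergent Gaussian integral, which never vanishes. As $\chi$ is arbitrary, $\tr_Pu=W(0,0)u=0$. Hence $u=0$.
\end{proof}

\section{The gauge and the proofs of the theorems}\label{sec:gauge}
The tensor $f$ is tangential, whereas ellipticity holds in the gauge $\delta_\ep u=0$. Passing from one gauge to the other costs two derivatives, which the iteration below can afford.

\begin{proof}[Proof of Theorem~\ref{thm:estimate}]
Take $U$ from Proposition~\ref{prop:elliptic}, a neighborhood $U_0\Subset U$ of $0$, and $\phi_1\in C_c^\infty(U)$ equal to $1$ near $\overline{U_0}$. By Lemma~\ref{lem:d}, $\delta_\ep d_\ep$ is elliptic. Let $\mathcal B\in\Psi^{-2}$ be a parametrix for it over $\supp\phi_1$. For $u\in C_c^\infty(U_0)$ set
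\[
v=\phi_1\mathcal B\delta_\ep u,\qquad w=u-d_\ep v.
\]
By pseudolocality, the map $u\mapsto\delta_\ep w$ is negligible. By Lemma~\ref{lem:d}, so is $u\mapsto N_jw-N_ju$. Since $w$ is supported in $\supp\phi_1$, the elliptic estimate gives, for small $\ep$,
\begin{equation}\label{eq:w}
\|w\|_{H^2_\ep}\le C\sum_j\|N_ju\|_{H^{k+3}_\ep}+O(\ep^\infty)\|u\|_{L^2}.
\end{equation}

Now let $u$ be tangential. Then \eqref{eq:d} implies
\[
(\ep^2\pa_x+1)v_0=-w_{00},\qquad(\ep^2\pa_x+1)v_j-2\ep^2\Gamma^l_{xj}v_l=-2w_{0j}-\ep\pa_jv_0.
\]
By the Fourier transform, $\ep^2\pa_x+1$ is bounded below by $1$ on every $H^s_\ep$. The first equation gives $\|v_0\|_{H^2_\ep}\le\|w\|_{H^2_\ep}$. The second then gives $\|v\|_{H^1_\ep}\le C\|w\|_{H^2_\ep}$ for small $\ep$. Thus
\[
\|u\|_{L^2}\le\|w\|_{L^2}+\|d_\ep v\|_{L^2}\le C\|w\|_{H^2_\ep},
\]
and the last term of \eqref{eq:w} can be absorbed.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:local}]
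Choose $c>0$ with $\{\kappa|y|^2\le x\le3c\}\subset U_0$. Let $f_1$ be $f$ times a cutoff in $x$ that equals $1$ for $x\le2c$ and $0$ for $x\ge3c$. By \eqref{eq:support}, $f_1\in C_c^\infty(U_0)$. Put
\[
\ell(s)=\|f_1\|_{L^2(\{x\le s\})},\qquad A(\tau)=\sup_{s\in\RR}e^{-\tau s}\ell(s),\qquad\tau=\ep^{-2}.
\]
Then $A(\tau)\le\|e^{-\tau x}f_1\|_{L^2}$. Since $f_1$ is smooth and vanishes for $x\le0$, we have $A(\tau)=O(\tau^{-\infty})$.

We apply Theorem~\ref{thm:estimate} to $u=e^{-\tau x}f_1$, for which $F=f_1$. All derivatives of $f_1$ are bounded, so interpolation on half-spaces gives
\[
\|f_1\|_{C^2(\{x\le s\})}\le C\ell(s)^{9/10},
\]
with $C$ independent of $s$. Let $(z,\lambda,b)$ lie in the support of the cutoffs in \eqref{eq:N}, with $x=x(z)\le c$. Consider the ball of radius $\ep^2$ about $(z,\ep\lambda,b,0)$ in the space of parameters. By \eqref{eq:height}, the corresponding graphs lie below the level $x+C\ep^2$, which is less than $2c$ for small $\ep$. On them $f_1=f$. Lemma~\ref{lem:quadratic} therefore gives
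\[
|R_\psi f_1|\le C\ell(x+C\ep^2)^{9/5}
\]
on this ball. The function $R_\psi f_1$ has bounded derivatives of all orders. Interpolating on the ball, we see that its derivatives of order at most $k+4$ at the center are bounded by $C\tau^{k+4}\ell(x+C\ep^2)^{3/2}$.

Where $x(z)\ge c$ we only use that these derivatives are bounded and that $e^{-\tau x}\le e^{-c\tau}$. Since $\sup_se^{-\tau s}\ell(s)^{3/2}=A(2\tau/3)^{3/2}$, Theorem~\ref{thm:estimate} yields
\[
A(\tau)\le C\tau^{C_0}\big(A(2\tau/3)^{3/2}+e^{-c\tau}\big)
\]
for all large $\tau$, with fixed $C,C_0\ge1$.

Let $m(\tau)=\max(A(\tau),e^{-c\tau})$. Then $m(\tau)\le2C\tau^{C_0}m(2\tau/3)^{3/2}$. With $\tau_j=(3/2)^j\tau_0$, this says
\[
\frac{\log m(\tau_j)}{\tau_j}\le\frac{\log m(\tau_{j-1})}{\tau_{j-1}}+\frac{\log(2C\tau_j^{C_0})}{\tau_j}.
\]
Summing, we get for all $j$
\[
\frac{\log m(\tau_j)}{\tau_j}\le\frac{\log m(\tau_0)+C_1\log\tau_0}{\tau_0},
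\]
where $C_1$ does not depend on the large number $\tau_0$. As $m(\tau)=O(\tau^{-\infty})$, we can fix $\tau_0$ so that the right side is a negative number $-s_0$. Then $\ell(s)\le e^{\tau_j(s-s_0)}$ for all $j$. Letting $j\to\infty$ shows that $f_1=0$ on $\{x<s_0\}$. So $f=0$ near $p$.
\end{proof}

We pass to the global theorem by layer stripping. Since $g'$ is not assumed to be complete, we use the surfaces $\Sigma'(\Gamma)$ to continue the isometry up to a leaf.

\begin{proof}[Proof of Theorem~\ref{thm:global}]
Recall that two isometric immersions of a connected open set coincide if they agree to first order at one point. Let $s\in[0,t_1]$ be the supremum of the levels for which $\{t<s\}$ has an isometric embedding into $(M,g')$ equal to the identity outside $\Omega$. These embeddings are compatible, so they define such an embedding $\Psi$ on $\{t<s\}$. Suppose that $s<t_1$.

\emph{Step 1: $\Sigma'(\Gamma_{z,P})=\Psi(\Sigma_{z,P})$ when $t(z)<s$.} The right side is a nondegenerate $g'$-extremal surface with anchor $\Gamma_{z,P}$, and both sides depend continuously on $(z,P)$. The set where they agree is closed, and it is open by local uniqueness. It contains all pairs with $t(z)<0$, and any pair can be joined to one of these by moving $z$ down a $t$-line.

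\emph{Step 2: $\Psi$ extends smoothly and injectively to $\{t\le s\}$.} Only points $p\in\{s\}\times B$ need attention. Let $z_j\to p$ from below along the $t$-line, and let $P_j\to P$ with $P_j\subset\ker dt(z_j)$. By Step 1, $\Psi(z_j)$ lies on surfaces that converge to the compact spacelike surface $\Sigma'(\Gamma_{p,P})$. Along a subsequence it converges to a point of that surface. This point is not on the anchor, since $\Psi$ is injective and is the identity near the anchor.

Moreover, $d\Psi(z_j)$ maps unit vectors in $P_j$ to unit vectors tangent to these surfaces, so it is bounded on $P_j$. Using two different planes $P$, we see that it is bounded on $\ker dt$. Being an isometry, it is then bounded on the unit normal too. So a subsequence of $d\Psi(z_j)$ converges.

It follows that for large $j$ in this subsequence the map
\[
\exp^{g'}_{\Psi(z_j)}\circ\,d\Psi(z_j)\circ(\exp^g_{z_j})^{-1}
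\]
is a diffeomorphism on a neighborhood of $p$ independent of $j$. Fix such a $j$. All points sufficiently close to $p$ are joined to $z_j$ by short timelike geodesics, along which $t$ increases. The map therefore agrees with $\Psi$ near $p$ in $\{t<s\}$, and it gives the extension.

If two distinct points of $\{t\le s\}$ had the same image, they would be interior points. Since $g'$ is time-oriented, a short timelike curve from the image point, in the direction of decreasing $t$, would lift to $\{t<s\}$ near both. This contradicts the injectivity of $\Psi$ there. By continuity, Step 1 now holds for $t(z)=s$ as well.

\emph{Step 3: $\Psi$ extends past the leaf.} Fix $p\in\{s\}\times B$ and extend $\Psi$ near $p$ to a local diffeomorphism $\tilde\Psi$. The metrics $g$ and $\tilde\Psi^*g'$ agree on $\{t\le s\}$. For $\Gamma$ near $\Gamma_{p,P}$, the map $\tilde\Psi$ takes the nearby $\tilde\Psi^*g'$-extremal surface with anchor $\Gamma$ to $\Sigma'(\Gamma)$, by Step 2 and local uniqueness. So the areas agree. Theorem~\ref{thm:local}, applied to $t-s$, extends $\Psi$ to an isometry on a neighborhood of $p$.

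Each of these extensions is obtained by matching the normal geodesics of the leaf and of its image. They therefore fit together on $(s-\varrho,s+\varrho)\times B'$, for some $\varrho>0$ and some neighborhood $B'$ of $B$. Along the $t$-lines over $B'\setminus B$, both this map and the identity are isometries, and they agree for $t<s$. Hence they agree everywhere there. We obtain an isometric immersion of $\{t<s+\varrho\}$ that is the identity outside $\Omega$.

This immersion is injective on $\{t\le s\}$, locally injective, and the identity outside a set whose intersection with $\{t\le s+\varrho/2\}$ is compact. So it is injective after $\varrho$ is decreased. This contradicts the definition of $s$, and hence $s=t_1$.

Finally, suppose $t_1=\infty$ and $g=g'$ for large $t$. For large $t$, both $\Psi$ and the identity are isometries and they agree near $\pa M$, so they coincide. Then $\Psi$ is the identity outside a compact set. Its image is open and closed, so it is onto.
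\end{proof}

It remains to check the hypotheses in the cases named in the introduction.

\begin{prop}\label{prop:examples}
\textup{(a)} If \eqref{eq:convex} holds, every sufficiently small normal coordinate ball about $p$ contains probes at $(p,P)$ for all $P$.

\textup{(b)} Let $M$ be a cylinder $\{|y|\le R_0\}$ in Minkowski space, or a cylinder $\{\varrho\le R_0\}$ in anti-de Sitter space with metric
\[
-\cosh^2\!\varrho\,dT^2+d\varrho^2+\sinh^2\!\varrho\,d\omega^2,
\]
and let $B$ be a smaller concentric ball. There is a function $t$ for which \textup{(F)} holds with $t_1=\infty$. The same is true for every smooth metric that is uniformly close to these in $C^m$, for a sufficiently large fixed $m$.
\end{prop}

\begin{proof}
(a) Condition \eqref{eq:convex} says that $\tr_P\nabla^2t<0$ for every $P$. Dilate normal coordinates by $1/r$, so that the rescaled metric is Minkowskian up to $O(r^2)$. Solve the extremal surface equation for graphs over the disc of radius $2$ in $P$, with boundary values given by small harmonic polynomials of degree at most two. By the implicit function theorem we can prescribe the value, the gradient and the trace-free Hessian at the origin.

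Take the value and the gradient to be zero. Choose the trace-free Hessian, of size $O(r)$, so that the Hessian of $t|_\Sigma$ at $p$ is a multiple of the metric. Its trace is $\tr_P\nabla^2t$, so it is negative definite. The graph is $r$ times a harmonic quadratic polynomial, up to $O(r^2)$. Hence, as $r\to0$, the function $r^{-2}(t-t(p))|_\Sigma$ tends in $C^2$ to a negative definite quadratic form, and the Jacobi operator tends to the Laplacian. All this is uniform in $P$. The part of the graph in the unit ball is the required probe.

(b) In Minkowski space with time $T$, take $t=T-c|y|^2$, where $0<2cR_0<1$. This function is strictly concave on spacelike planes, so the flat discs tangent to its level sets are probes.

In anti-de Sitter space take $t=T+\arcsin(c/\cosh\varrho)$, where $0<c<1$. The function $V_s=\cosh\varrho\,\sin(T-s)$ satisfies $\nabla^2V_s=V_sg$ and $g(\nabla V_s,\nabla V_s)=V_s^2-1$. The leaf $\{t=s\}$ is a component of $\{V_s=-c\}$, so it is spacelike. Let $\Sigma$ be the complete totally geodesic hyperbolic $k$-space tangent to $P$ at a point $z$ of this leaf. On it
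\[
V_s=-c\cosh\operatorname{dist}(z,\cdot).
\]
Thus $t|_\Sigma$ has a nondegenerate maximum at $z$ and is less than $s$ elsewhere. The function $\cosh^2\varrho=V_s^2+V_{s+\pi/2}^2$ is proper and strictly convex on $\Sigma$. So $\Sigma\cap M$ is a disc meeting $\pa M$ transversally. Its Jacobi operator is $\Delta-k$, which has no Dirichlet kernel.

In both cases the discs form a compact family modulo time translations, and each is determined continuously by its anchor. The implicit function theorem defines $\Sigma(\Gamma)$ on a uniform neighborhood $\cG$ of these anchors, also for nearby metrics. A nearby totally geodesic disc is determined by its $1$-jet over $z$. For a nearby metric, a second application of the implicit function theorem thus selects, continuously in $(z,P)$, the anchor of one such disc for which $\Sigma(\Gamma)$ is tangent to $P$ at $z$. The remaining conditions in the definition of a probe are open.
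\end{proof}

\end{document}
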